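# A short proof of the exact overlaps conjecture and of the Rapaport–Varjú theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof that a self-similar measure on the line has dimension min{1, entropy rate / Lyapunov exponent}. This formula was proved in 2026 by OpenAI and by Kittle and Kogler. Its homogeneous case contains the main theorems of Rapaport and Varjú on systems of three maps. Our proof dispenses with the inequality for the entropy lost under addition, which is the core of the earlier proofs. It uses a single block of digits, and needs neither Hochman's theorem nor any number theory.

## 1. Introduction

Let $f_j(x)=\lambda_jx+t_j$, $1\le j\le m$, be maps of $\mathbb R$ with $0<|\lambda_j|<1$. Let $p$ be a positive probability vector, and let $\mu=\sum_jp_j\,f_j\mu$ be the self-similar measure. Take independent $\omega_1,\omega_2,\dots$ with law $p$, and put

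$$g_n=f_{\omega_1}\circ\dots\circ f_{\omega_n},\qquad h=\lim_{n\to\infty}\frac{H(g_n)}n,\qquad \chi=-\sum_jp_j\log|\lambda_j|.$$

Here $H$ is Shannon entropy, logarithms have base 2, and the limit exists by subadditivity. The system has *no exact overlaps* if distinct words of equal length give distinct maps. In that case $h=H(p)$.

**Theorem 1.** $\dim\mu=\min\{1,h/\chi\}$.

Sections 2–4 prove this for homogeneous systems, where all $\lambda_j$ are equal. Section 5 treats unequal ratios.

### The theorems of Rapaport and Varjú

The paper [RV] studies the systems $f_j(x)=\lambda x+a_j+b_j\tau$, where $a_j,b_j$ are fixed integers and $(\lambda,\tau)\in(0,1)\times\mathbb R$. The main example is $\{\lambda x,\lambda x+1,\lambda x+\tau\}$. Call $(\lambda,\tau)$ *exceptional* if there are no exact overlaps and yet $\dim\mu<\min\{1,H(p)/\log\lambda^{-1}\}$. The main results of [RV] are the following.

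- **(a)** For every $\varepsilon>0$ and infinitely many $n$, an exceptional parameter lies within $\exp(-n^{1/\varepsilon})$ of an algebraic parameter of controlled degree and height that has small $n$-step entropy and lies on no curve of small entropy rate (Theorems 1.3 and 3.1). Hence the exceptional set has Hausdorff dimension zero.
- **(b)** If a certain question about Mahler measures has an affirmative answer, no parameter is exceptional (Theorems 1.6 and 3.4).
- **(c)** For three maps with equal weights, no parameter with $\lambda>2^{-2/3}$ is exceptional (Theorem 1.8).

The homogeneous case of Theorem 1 shows that **no parameter is exceptional**, for any $a_j$, $b_j$ and $p$. This gives (c), and gives (b) without its hypothesis. It also gives (a) in full, since the hypothesis of (a) is never met. We do not need or address the Mahler measure question, nor the partial answer to it in [RV, Theorem 1.7], which serves there to prove (c).

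### Previous proofs

Special cases of the exact overlaps conjecture were proved by Hochman [Ho], by Varjú [V2] building on Breuillard–Varjú [BV], by Rapaport [R1], by Rapaport–Varjú [RV] and by Feng–Feng [FF]. Theorem 1 itself is due to OpenAI [O] and, independently, Kittle and Kogler [KK]. Rapaport [R2] extended the argument of [O] to diagonal self-affine systems and streamlined it in the homogeneous case.

These three proofs each have two substantial steps.

1. They bound the entropy lost in adding $k$ independent variables by a sum over scales of pair masses or local variances. This is done with random nested partitions in [O, Lemma 3.2], with Poisson partitions and a Margulis–Russo formula in [KK, Theorem 1.3], and with adapted partitions in [R2, Theorem 3.4].
2. They accumulate the resulting gains. In [O] and [R2] this uses many widely separated block lengths and disjoint bands of scales. In [KK] it uses Hochman's theorem and variance summation.

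The paper [KK] also describes a 16-page supplementary proof, which I have not consulted. According to that description, it has a different ending but includes step 1.

### What is new

The new contribution is the proof, which has neither of these two steps. For a bounded real random variable $V$ and $r,R>0$, put

$$H(V;r)=\int_0^1H(\lfloor V/r+t\rfloor)\,dt,\qquad H(V;r|R)=H(V;r)-H(V;R).$$

Write $kF=F+\dots+F$ for the $k$-fold sumset. The proof rests on the following entropy increase inequality, in which the distances between points of $F$ play no role.

**Proposition 2.** *Let $X$ be a bounded real random variable. Suppose that, for some $d<1$ and $C_0\ge0$,*

$$H(X;r|R)\le d\log(R/r)+C_0\qquad\text{for all }0<r\le R.\tag{1}$$

*Let $Y$ be independent of $X$, with values in a finite set $F\subset\mathbb R$ such that $|kF|\le(k+1)^A$ for all $k\ge1$. Then*

$$H(Y)\le C\,A^{4/5}D(Y)^{1/5},\qquad\text{where }\ D(Y)=\lim_{\ell\to\infty}\big(H(X+Y;2^{-\ell})-H(X;2^{-\ell})\big).$$

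*The limit is over integers $\ell$, and $C$ depends only on $d$ and $C_0$.*

Step 1 is replaced by a crude bound for a single variable (Lemma 3). This bound loses a fourth root. We recover the loss from the fact that an event of probability $c$ is likely to occur in $1/c$ independent trials (Lemma 5). Step 2 is replaced by one use of the chain rule, which gives $D=o(n)$ for a suitably conditioned block of $n$ digits.

**Borrowed ideas.** The averaged entropy $H(V;r)$ comes from Wang [W] and Varjú [V1], and decomposition into fair two-point laws from [V1]. Our $c_r$ is essentially the pair capacity of [O]. The use of the polynomial growth of $k$-fold sums is due to [O] and [KK]. Lemmas 4 and 6 are variants of the two-point gain and non-saturation lemmas of [V1], [BV] and [O]. Conditioning a block on its cell follows [Ho]. The conditioning on slopes in Section 5 follows [GSSY] and [O]. Everything we need from these sources is proved below.

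**Quoted results.** We use textbook information theory [CT] and the standard fact underlying the definition of $\dim\mu$. Namely, $\log\mu([x-r,x+r])/\log r$ converges, as $r\to0$, for $\mu$-almost every $x$ to a constant $\dim\mu\in[0,1]$ [FH, Theorem 2.8]. Consequently [Y], if $X$ has law $\mu$, then

$$\lim_{r\to0}\frac{H(X;r)}{\log(1/r)}=\dim\mu.\tag{2}$$

## 2. Standard facts about entropy at a scale

Throughout, $U$ is uniform on $[0,1]$, $B$ is uniform on $\{0,1\}$, and $J_N$ is uniform on $\{0,\dots,N-1\}$. These variables are independent of each other and of all others, unless a coupling is specified. A *dyadic* scale is an element of $\{2^\ell:\ell\in\mathbb Z\}$.

If $r\le r'$, an interval of length $r'$ meets at most $3r'/r$ cells of a grid of mesh $r$. An interval of length $r$ meets at most two cells of a grid of mesh $r'$. Hence, for all $r,r'>0$,

$$|H(V;r)-H(V;r')|\le|\log(r/r')|+2.\tag{3}$$

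The density of $V+rU$ at $x$ is $r^{-1}\mathbb P(x-r\le V<x)$. Write $\mathcal H$ for differential entropy. Substituting $x=r(j+1-t)$, with $j\in\mathbb Z$ and $t\in[0,1)$, gives

$$H(V;r)=\mathcal H(V+rU)-\log r.$$

In particular, $H(aV+b;|a|r)=H(V;r)$ for $a\ne0$. Since $U+J_N$ has the law of $NU$, we also get

$$H(V;r|Nr)=\log N-I(J_N;V+rU+rJ_N)=H(J_N\mid V+rU+rJ_N).\tag{4}$$

Conditioning reduces entropy, so (4) shows that $H(V;r|Nr)$ is concave in the law of $V$. It is also translation invariant. It therefore does not decrease when an independent variable is added to $V$.

Now fix a bounded $X$. For finitely supported $Y$ independent of $X$, put

$$D_r(Y)=H(X+Y;r)-H(X;r)=I(Y;X+Y+rU).$$

This is concave in the law of $Y$. For independent $X,Y,Y'$ we have

$$0\le D_r(Y)\le H(Y;r)\le H(Y),\qquad D_r(Y+Y')\le D_r(Y)+D_r(Y').\tag{5}$$

Indeed, data processing gives

$$I(Y;X+Y+Y'+rU)\le I(Y;X+Y+rU)\le I(Y;Y+rU),$$

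and these three terms are $D_r(Y+Y')-D_r(Y')$, $D_r(Y)$ and $H(Y;r)$. The subadditivity in (5) is the Kaimanovich–Vershik inequality [KV].

Finally, for every positive integer $N$,

$$D_r(Y)-D_{Nr}(Y)=H(X+Y;r|Nr)-H(X;r|Nr)\ge0.\tag{6}$$

So the limit $D(Y)$ exists and equals the supremum of $D_r(Y)$ over dyadic $r$.

## 3. Proof of Proposition 2

In this section, sums over $r$ run over all dyadic scales. Define

$$c_r=\max\ \mathbb P\big(r<|Y-Y'|\le2r\big),$$

where the maximum is over all couplings $(Y,Y')$ of the law of $Y$ with itself. It is attained because $F$ is finite.

**Lemma 3.** $H(Y)\le C_1\sum_rc_r^{1/4}$, *where $C_1$ is an absolute constant.*

*Proof.* We have $H(Y;r)=H(Y)$ for small $r$, and $H(Y;r)\to0$ as $r\to\infty$. So by (4),

$$H(Y)=\sum_rH(Y;r|2r)=\sum_rH(B\mid Y+rU+rB).$$

Fix $r$. Let $\varphi$ be the density of $Y+rU$, and put $b=\int\min\{\varphi(x),\varphi(x-r)\}\,dx$. The best guess of $B$ from $Y+rU+rB$ is wrong with probability $b/2$. By Fano's inequality, $H(B\mid Y+rU+rB)$ is at most the binary entropy of $b/2$, which is $O(\sqrt b)$.

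Take a maximal coupling of the densities $\varphi(x)$ and $\varphi(x-r)$, and then sample the summands conditionally on the sums. This couples two copies $(Y,U)$ and $(Y',U')$ of $(Y,U)$ so that the event

$$Y+rU=Y'+rU'+r$$

has probability $b$. On this event, almost surely,

$$0<rU'\le Y-Y'\le2r.$$

Hence $2^{-j}r<Y-Y'\le2^{1-j}r$ for some integer $j\ge0$, and for this $j$ we have $U'\le2^{1-j}$. Therefore

$$b\le\sum_{j\ge0}\min\{c_{2^{-j}r},\,2^{1-j}\}.$$

Using $\min\{x,y\}\le\sqrt{xy}$ and the subadditivity of the square root, we get

$$\sqrt b\le\sum_{j\ge0}2^{(1-j)/4}\,c_{2^{-j}r}^{1/4}.$$

Summing over $r$ proves the lemma. ∎

Fix an integer $N\ge2$ with $(1-d)\log N\ge C_0+7$. Put $M=2^{N+1}$ and

$$G_r(\cdot)=D_r(\cdot)-D_{Mr}(\cdot).$$

By (4) and (6), $G_r$ is nonnegative, translation invariant and concave. It does not decrease when an independent variable is added to its argument.

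**Lemma 4.** *If $r<a\le2r$, then $G_r(aB)\ge2^{-N}$.*

*Proof.* By (3), (4) and (1),

$$D_r(aJ_N)\ge D_a(aJ_N)-6=\log N-H(X;a|Na)-6\ge1.$$

Let $S$ be a sum of $N-1$ independent fair bits. It takes each of the values $0,\dots,N-1$ with probability at least $2^{1-N}$. So its law is a mixture in which the law of $J_N$ has weight $N2^{1-N}$. By (5) and concavity,

$$(N-1)D_r(aB)\ge D_r(aS)\ge N2^{1-N}.$$

Thus $D_r(aB)\ge2^{1-N}$.

A randomly shifted grid of mesh $Mr$ separates $0$ from $a$ with probability $a/(Mr)$. So (5) gives

$$D_{Mr}(aB)\le H(aB;Mr)=\frac a{Mr}\le2^{-N}.$$

Subtracting proves the lemma. ∎

Let $S_k$ be a sum of $k$ independent copies of $Y$.

**Lemma 5.** *For every $k\ge1$,*

$$\sum_r\big(1-(1-c_r)^k\big)\le(N+1)2^N\,D(S_k).$$

*Proof.* Fix $r$. Take $k$ independent pairs $(Y_i,Y_i')$, each distributed as a coupling that attains $c_r$. Choose one entry from each pair by an independent fair coin. The sum of the chosen entries has the law of $S_k$.

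Conditionally on the pairs, this sum is distributed as a translate of $\sum_i|Y_i-Y_i'|B_i$, where the $B_i$ are independent fair bits. With probability $1-(1-c_r)^k$, some $|Y_i-Y_i'|$ lies in $(r,2r]$. In that case the conditional law has $G_r\ge2^{-N}$, by Lemma 4 and because adding the other terms cannot decrease $G_r$. In every case it has $G_r\ge0$. By concavity,

$$2^{-N}\big(1-(1-c_r)^k\big)\le G_r(S_k)=D_r(S_k)-D_{2^{N+1}r}(S_k).$$

Sum this over any finite range of consecutive dyadic scales. The right side telescopes, leaving at most $N+1$ positive terms, each at most $D(S_k)$. ∎

*Proof of Proposition 2.* In this proof $k$ runs over $1,2,4,8,\dots$, and $\ll$ hides constants depending only on $d$ and $C_0$.

If $0<c\le1$, one such $k$ satisfies $1/k\le c<2/k$, and for it $1-(1-c)^k\ge1/2$. So for all $c\in[0,1]$,

$$c^{1/4}\le3\sum_kk^{-1/4}\big(1-(1-c)^k\big).$$

Lemmas 3 and 5 now give

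$$H(Y)\ll\sum_kk^{-1/4}D(S_k).$$

By (5), we have both $D(S_k)\le kD(Y)$ and $D(S_k)\le\log|kF|\le A\log(k+1)$. Take the geometric mean of these two bounds, with weights $1/5$ and $4/5$. This yields

$$H(Y)\ll A^{4/5}D(Y)^{1/5}\sum_kk^{-1/20}\big(\log(k+1)\big)^{4/5}.$$

The series converges because $k$ runs over powers of 2. ∎

## 4. Proof of Theorem 1 for homogeneous systems

Let $X$ have law $\mu$ and be independent of $(\omega_i)$. Put $d=\dim\mu$. Constants may now depend on the maps and on $p$. The first lemma does not require homogeneity.

**Lemma 6.** *Inequality (1) holds for some $C_0$.*

*Proof.* Let $N\ge2$ be any integer, let $0<s\le r$, and put $\lambda_*=\min_j|\lambda_j|$. Iterate the identity $\mu=\sum_jp_jf_j\mu$, stopping each word as soon as its slope has modulus at most $s/r$. This writes $\mu$ as a finite mixture of affine images of itself, with slopes of modulus in $[\lambda_*s/r,\,s/r]$. Concavity, scaling and (3) give

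$$H(X;s|Ns)\ge H(X;r|Nr)-C',$$

where $C'$ depends only on $\lambda_*$.

Average this over $s=rN^{-1},\dots,rN^{-n}$. The left side telescopes, and by (2) its average tends to $d\log N$ as $n\to\infty$. So $H(X;r|Nr)\le d\log N+C'$. For general $R\ge r$, take $N=\lceil2R/r\rceil$ and use (3). ∎

Suppose now that all $\lambda_j$ equal $\lambda$. Write

$$g_n(x)=\lambda^n(x+T),\qquad T=\sum_{i=1}^nt_{\omega_i}\lambda^{i-1-n},\qquad K=\lfloor T\rfloor.$$

Then $H(T)=H(g_n)$. Since $g_n(X)$ has law $\mu$,

$$H(X+T;r)=H(X;2^{-\chi n}r)\qquad\text{for all }r>0.\tag{7}$$

As $X+T-K$ is bounded uniformly in $n$, (7) and (2) give

$$H(K)=H(X+T;1)+O(1)=d\chi n+o(n).\tag{8}$$

Since $H(K)\le H(T)$, it follows that $d\le\min\{1,h/\chi\}$. If $d=1$ we are done. So assume $d<1$. It remains to show that $H(T\mid K)=o(n)$, for then (8) gives $h=d\chi$.

Let $T_K$ denote the conditional law of $T$ given $K$. For $r\le1$, put $W=X+T+rU$. By (7) and Lemma 6,

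$$I(T;W)=H(X;2^{-\chi n}r)-H(X;r)\le d\chi n+C_0.$$

Also $W-K$ is bounded, so $I(K;W)=H(K)-O(1)$. Since $K$ is a function of $T$, the chain rule and (8) give

$$\mathbb E\,D_r(T_K)=I(T;W\mid K)=I(T;W)-I(K;W)\le d\chi n-H(K)+O(1)=o(n).\tag{9}$$

This bound does not depend on $r$. Letting $r\to0$ through dyadic scales, with $n$ fixed, we get $\mathbb E\,D(T_K)=o(n)$.

A sum of $k$ values of $T$ is a linear combination of the $mn$ numbers $t_j\lambda^{i-1-n}$ with coefficients in $\{0,\dots,k\}$. So Proposition 2 applies to every $T_K$ with $A=mn$. By Jensen's inequality,

$$H(T\mid K)\le C(mn)^{4/5}\big(\mathbb E\,D(T_K)\big)^{1/5}=o(n).$$

This proves Theorem 1 for homogeneous systems, and with it (a), (b) and (c). ∎

## 5. Unequal contraction ratios

We repeat the argument after conditioning on slopes. Write $g_n(x)=\rho(x+T)$, where the slope $\rho$ is now random. As before, put $K=\lfloor T\rfloor$ and $W=X+T+rU$.

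The slope takes at most $(n+1)^m$ values, so $H(\rho)=O(\log n)$. Moreover $\log|\rho|+\chi n$ is a sum of $n$ independent, bounded, centred variables, so its mean absolute value is $O(\sqrt n)$. Let $H_\rho$ denote entropy computed under the conditional law given $\rho$. Scaling and (3) give, uniformly in $r>0$,

$$\begin{aligned}\mathbb E\,H_\rho(X+T;r)&=\mathbb E\,H_\rho(g_n(X);|\rho|r)\\&=\mathbb E\,H_\rho(g_n(X);2^{-\chi n}r)+O(\sqrt n)\\&=H(X;2^{-\chi n}r)+O(\sqrt n).\end{aligned}$$

The last step holds because conditioning on $\rho$ changes entropy by at most $H(\rho)$.

This replaces (7). With $r=1$ it gives

$$H(K\mid\rho)=d\chi n+o(n),$$

so again $d\le\min\{1,h/\chi\}$, and we may assume $d<1$. With Lemma 6 it gives $I(T;W\mid\rho)\le d\chi n+O(\sqrt n)$. As in (9), uniformly in $r\le1$,

$$I(T;W\mid K,\rho)=I(T;W\mid\rho)-H(K\mid\rho)+O(1)=o(n).\tag{10}$$

To obtain the sumset bound, fix $q\ge1$ and let $n$ run over multiples of $q$. Split $g_n$ into $n/q$ consecutive blocks of $q$ maps, and write the $i$-th block as $x\mapsto\theta_ix+\beta_i$. The vector $\Theta=(\theta_i)$ determines $\rho$, and

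$$H(\Theta)\le\frac nq\,m\log(q+1),\qquad T=\rho^{-1}\sum_{i=1}^{n/q}\theta_1\cdots\theta_{i-1}\beta_i.$$

Each $\beta_i$ takes at most $m^q$ values. So, given $\Theta$, a sum of $k$ values of $T$ is a linear combination of at most $m^qn$ fixed numbers with coefficients in $\{0,\dots,k\}$. Thus Proposition 2 applies, with $A=m^qn$, to the conditional laws $T_{K,\Theta}$ of $T$ given $(K,\Theta)$.

Since $D_r$ is concave and $\Theta$ determines $\rho$, we have

$$\mathbb E\,D_r(T_{K,\Theta})\le I(T;W\mid K,\rho).$$

So (10) gives $\mathbb E\,D(T_{K,\Theta})=o(n)$. For fixed $q$, Proposition 2 and Jensen's inequality now yield $H(T\mid K,\Theta)=o(n)$. Since $(\Theta,T)$ determines $g_n$,

$$H(g_n)\le H(\Theta)+H(K\mid\rho)+H(T\mid K,\Theta)\le\frac nq\,m\log(q+1)+d\chi n+o(n).$$

Divide by $n$, let $n\to\infty$, and then let $q\to\infty$. This gives $h\le d\chi$ and completes the proof of Theorem 1. ∎
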